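\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\Per}{{\rm Per}}
\newcommand{\Leb}{{\rm Leb}}
\newcommand{\htop}{h_{\rm top}}

\title{The Artin--Mazur theorem for flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every closed manifold, and in every $C^r$ topology, there is a dense set of vector fields whose periodic orbits are all hyperbolic and grow at an exponential rate no larger than the topological entropy. This answers the question on vector fields raised by Artin and Mazur in 1965.

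The vector fields are random analytic perturbations that leave the zeros in place. The zeros may be degenerate or non-isolated. Near them we use flow boxes scaled by the speed of the flow, which have uniform size in the rescaled metric of Buzzi, Crovisier, Lima, Luo and Yang.
\end{abstract}

\maketitle

\section{Introduction}

In 1965, Artin and Mazur proved that, for a dense set of $C^r$ self-maps of a closed manifold, the number of isolated periodic points of period $n$ grows at most exponentially \cite{AM}. Kaloshin later showed that all periodic points can be required to be hyperbolic \cite{K99}. Density cannot be improved to Baire genericity, since there are open sets of diffeomorphisms in which the generic growth is superexponential \cite{K00,BDF}.

Artin and Mazur raised the same question for vector fields. Their proof approximates a map by an algebraic one and applies a B\'ezout bound. This has no direct counterpart for flows, because the flow of a polynomial vector field is transcendental. Exponential bounds are known under dynamical assumptions: for expansive flows \cite{BW} and, by recent work of Morales, Rego and Wen, for a $C^1$ open and dense set of star flows \cite{MRW}; see also \cite{PYYZ}. Perturbative methods need no such assumption, but the bounds they have given for maps are larger than exponential \cite{Y85,KH}. In the opposite direction, the growth rate of a $C^1$ generic vector field is at least its entropy \cite{WYZ}. To our knowledge the question of Artin and Mazur has remained open.

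In this paper we answer it in every dimension, with the topological entropy as the exponent. Let $M$ be a closed manifold of dimension $d\geq 2$, with a real analytic structure. For a vector field $X$ with flow $\vf=\{\vf^t\}$, let $\htop(X)$ be the topological entropy of $\vf^1$. Let $\Per_T(X)$ be the number of periodic orbits of least period at most $T$. Zeros are not counted as periodic orbits.

\medskip\noindent
{\sc Artin--Mazur vector field:} We call $X$ an {\em Artin--Mazur vector field} if all its periodic orbits are hyperbolic and
$$
\limsup_{T\to\infty}\frac1T\log\Per_T(X)\leq\htop(X).
$$

\begin{maintheorem}
Let $X_0$ be an analytic vector field on $M$ such that, at every zero $p$, the linear part $DX_0(p)$ has no eigenvalue in $i\R\setminus\{0\}$. Then $X_0$ is a $C^\infty$ limit of analytic Artin--Mazur vector fields having the same zeros and the same linear parts as $X_0$.

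In particular, for every $1\leq r\leq\infty$, Artin--Mazur vector fields are dense in the space of $C^r$ vector fields on $M$.
\end{maintheorem}

The eigenvalue $0$ is allowed. So the zero set need not be finite, and periodic orbits may accumulate on it. Theorem \ref{t.detailed} is a more precise statement. It holds for almost every perturbation, and most of it needs no assumption on the zeros.

\subsection{Scheme of proof}

The proof has two independent parts:
\begin{enumerate}[(1)]
\item a random analytic perturbation makes the periodic orbits hyperbolic, with a very weak quantitative bound;
\item for an analytic flow this weak bound suffices, because the number of orbits depends only polynomially on its {\em logarithm}.
\end{enumerate}

By \cite{Whi} we may assume that $M$ is an analytic submanifold of $\R^m$, contained in the ball of radius $1/4$ about $0$. Let $\Pi(x)$ be the orthogonal projection onto $T_xM$.

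\medskip\noindent
{\sc Random perturbation:} Given an analytic vector field $X_0$ and a small $\epsilon>0$, let
\begin{equation}\label{e.family}
X_a(x)=X_0(x)+\epsilon\,|X_0(x)|^2\,\Pi(x)\sum_{\alpha\in\N^m}a_\alpha x^\alpha .
\end{equation}
The coefficients $a_\alpha$ are independent and uniformly distributed in $[-1,1]^m$. We write $\PP$ for the law of $a=(a_\alpha)$.

\medskip\noindent
{\sc Margin:} The {\em margin} of a square matrix $A$ is
$$
\mu(A)=\min\big(\{1\}\cup\{|\log|\lambda||:\lambda\text{ is a non-zero eigenvalue of }A\}\big).
$$
The margin of a periodic orbit is that of the derivative of its Poincar\'e map.

\medskip\noindent
{\sc Tempered vector field:} Let $\mathcal P_n(X)$ be the set of periodic orbits of least period at most $n$ that contain a point where $|X|\geq e^{-\sqrt n}$. We call $X$ {\em tempered} if, for all large $n$, every orbit in $\mathcal P_n(X)$ has margin at least $\exp(-\exp(n^{2/3}))$.

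\begin{theorem}\label{t.tempered}
Let $X_0$ be any analytic vector field on $M$, and let $\epsilon>0$ be small. Then $X_a$ is tempered for $\PP$-almost every $a$.
\end{theorem}

\begin{theorem}\label{t.count}
If $X$ is analytic and tempered, then $\limsup_{n}\frac1n\log\#\mathcal P_n(X)\leq\htop(X)$.
\end{theorem}

The perturbation in Theorem \ref{t.tempered} is built inside a flow box, and flow boxes degenerate near the zeros. Here we scale the boxes by the speed, which is also the scale in \cite[Theorem 1.1]{BCLLY}: once the metric is divided by the squared speed, the zeros move to infinity and the flow has bounded geometry. That work has its roots in Liao's scaled estimates, see \cite{GY}. Section \ref{s.rescaled} gives holomorphic scaled boxes, uniform in $a$. If all zeros are hyperbolic, every periodic orbit meets a fixed compact set of regular points and ordinary flow boxes would do. The scaled boxes are available for an arbitrary zero set.

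Theorem \ref{t.tempered} is proved in Section \ref{s.tempered}. The induction on almost periodic points, with its dichotomy between simple orbits and close returns, comes from Yomdin's quantitative Kupka--Smale theorem \cite{Y85}. Infinite-dimensional cubes of polynomial perturbations, and interpolation along an orbit, come from Kaloshin and Hunt \cite{KH}. For a flow one must control a perturbation along a whole curve, and Lemma \ref{l.control} does this within the analytic class.

Theorem \ref{t.count} is proved in Section \ref{s.count}, by constructing one plurisubharmonic function for each Bowen ball. The use of Lelong's inequality to count orbits goes back to Gromov \cite{Gro}. The principle that little complexity is hidden inside a small Bowen ball is Yomdin's \cite{Y87}, and Burguet applied it to periodic points of surface diffeomorphisms \cite{Bur}.

\subsection{Applications}

We give two consequences. Write $\ell(\gamma)$ for the least period of $\gamma$.

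\begin{corollary}
For a dense set of $C^r$ vector fields, $1\leq r\leq\infty$, the Ruelle zeta function $\prod_\gamma(1-e^{-s\ell(\gamma)})^{-1}$ converges to a holomorphic function without zeros on $\{\operatorname{Re}s>\htop(X)\}$.
\end{corollary}

\begin{proof}
For an Artin--Mazur vector field, $\sum_\gamma e^{-s\ell(\gamma)}$ converges absolutely and locally uniformly on this half-plane.
\end{proof}

The second shows that the exponent $\htop(X)$ cannot be lowered.

\begin{corollary}
If $d=3$ and $X$ is a $C^\infty$ Artin--Mazur vector field with $\htop(X)>0$, then $\frac1T\log\Per_T(X)\to\htop(X)$.
\end{corollary}

\begin{proof}
There is an ergodic measure of maximal entropy \cite{New}, and it is hyperbolic by the Ruelle inequality. By \cite[Theorem 1.4]{BCLLY}, the existence of such a measure gives $\Per_T(X)\geq ce^{T\htop(X)}/T$ for some $c>0$ and all large $T$.
\end{proof}

\subsection{Preliminaries}

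Let $\pi$ be the nearest point retraction onto $M$. We extend an analytic vector field $X$ as $X\circ\pi$, and then holomorphically to a neighborhood of $M$ in $\C^m$. We extend $f=|X_0|^2$ as the sum of the squares of the components of $X_0$.

The series in \eqref{e.family} converges uniformly on the polydisc of radius $1/2$. Hence the fields $X_a$ are holomorphic and uniformly bounded on a fixed neighborhood of $M$, and they tend to $X_0$ in the $C^\infty$ topology as $\epsilon\to0$, uniformly in $a$. We fix $\epsilon$ so small that $|X_a-X_0|\leq|X_0|/10$ on $M$. The letters $C$ and $c$ denote positive constants that may change from line to line. They depend only on $M$, $X_0$ and $\epsilon$.

\medskip\noindent
{\sc Linear Poincar\'e flow:} If $X(x)\neq0$, let $Q(x)$ be the orthogonal projection of $\R^m$ onto $N_x=T_xM\cap X(x)^\perp$. Define the $m\times m$ matrix
$$
\Psi^t(x)=Q(\vf^tx)\,D\vf^t(x)\,Q(x).
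$$
Then $\Psi^{t+s}(x)=\Psi^s(\vf^tx)\Psi^t(x)$ and $\|\Psi^t(x)\|\leq e^{C|t|}$. If $x$ has least period $t$, the margin of its orbit is $\mu(\Psi^t(x))$.

\medskip
For matrices of size at most $m$, and $S\geq1$, the margin has the following properties.
\begin{enumerate}[(M1)]
\item $\mu(AB)=\mu(BA)$, and $\mu(A)\leq\mu(A^j)\leq j\mu(A)$ for $j\geq1$.
\item If $\|A\|,\|A'\|\leq S$, then $|\mu(A)-\mu(A')|\leq CS\|A-A'\|^{1/m}$.
\item $\Leb\{A\in\R^{k\times k}:\|A\|\leq S,\ \mu(A)\leq\gamma\}\leq CS^{k^2}\gamma$ for $0<\gamma<1$.
\end{enumerate}
For (M2), evaluate the characteristic polynomial of $A'$ at an eigenvalue of $A$. For (M3), use polar coordinates: on each ray, the logarithm of the radius is confined to $k$ intervals of length $2\gamma$.

We also use three classical inequalities; see \cite[Chapter III]{Dem} and \cite[Theorem 6.4]{BM}.
\begin{enumerate}[$\circ$]
\item {\em Chern--Levine--Nirenberg.} If $K$ is a compact subset of a domain $U\subset\C^k$ and $v$ is continuous and plurisubharmonic (psh) on $U$, then $\int_K(dd^cv)^k\leq C(K,U)\sup_U|v|^k$.
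\item {\em Lelong.} A closed $k$-dimensional complex submanifold of the unit ball that contains $0$ has volume at least that of a flat $k$-dimensional ball of radius $1$.
\item {\em \L ojasiewicz.} If $g_1,g_2$ are analytic near a compact semianalytic set, and $g_2$ vanishes at every zero of $g_1$ in this set, then $|g_1|\geq c|g_2|^K$ on it for some $c,K>0$.
\end{enumerate}

\section{The rescaled metric}\label{s.rescaled}

Let $\nu=|X_0|$ and $M^*=\{\nu>0\}$. We give $M^*$ the metric $\overline g=g/\nu^2$, where $g$ is induced by $\R^m$. The factor $\nu^2$ is analytic, so the smoothing performed in \cite{BCLLY} is not needed. For $\overline g$, all the fields $X_a$ have norm between $9/10$ and $11/10$. The next proposition says that they have holomorphic flow boxes of uniform $\overline g$-size.

\begin{proposition}\label{p.tame}
There are constants $\tau,r_0,r_1\in(0,1)$, with $2r_1<r_0<\tau/10$, such that the following holds for every $X=X_a$ and every $p\in M^*$.
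\begin{enumerate}[{\rm (1)}]
\item $C^{-1}e^{-C|t|}\leq\nu(\vf^tp)/\nu(p)\leq Ce^{C|t|}$ for all $t\in\R$.
\item If $|s|\leq10\tau$, then $|X(\vf^sp)-X(p)|\leq|X(p)|/(10\sqrt m)$ and $|\vf^sp-p|\geq|s|\nu(p)/2$.
\item Let $\Delta\subset\C^d$ be the polydisc of radius $r_0$, and $B_p\subset\C^m$ the ball of center $p$ and radius $r_1\nu(p)$. There are holomorphic maps $h:\Delta\to\C^m$ and $y:B_p\to\Delta$ such that:
\begin{enumerate}[{\rm (a)}]
\item $h(0)=p$ and $\|Dh\|\leq C\nu(p)$;
\item $h$ restricts to a chart of $M$ on $\Delta\cap\R^d$, in which $X=\partial/\partial y_1$;
\item on $M\cap B_p$, the map $y$ is the inverse of this chart.
\end{enumerate}
\item $|f|\geq\nu(p)^2/2$ on $B_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (1) and (2) follow from $|\frac d{ds}X(\vf^sp)|\leq C|X(\vf^sp)|$. Part (4) holds for small $r_1$ because the extension of $X_0$ is Lipschitz.

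For (3), write $\nu=\nu(p)$. By compactness of $M$, there is a local analytic parametrization $\sigma$ of $M$ with $\sigma(0)=p$ that is holomorphic and bounded on a ball of $\C^d$, with radius and bound independent of $p$. We choose it so that $D\sigma(0)$ is an isometry sending the first axis to $\R X(p)$. Write $y=(y_1,y')$ and put
$$
h(y)=\vf^{y_1}\big(\sigma(0,\nu y')\big).
$$
We have $|X|\leq C\nu$ on the complex ball of center $p$ and radius $c\nu$. Hence $(h-p)/\nu$ is holomorphic and uniformly bounded on a fixed polydisc. The columns of its derivative at $0$ are orthogonal, with norms between $1/2$ and $2$. The Cauchy estimates and the inverse function theorem now give a uniform $r_0$ for which (a) and (b) hold, and a holomorphic inverse of $h$ on the part of the complexification of $M$ within distance $c\nu$ of $p$. We let $y$ be the composition of this inverse with $\pi$.
\end{proof}

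\section{Quantitative hyperbolicity: proof of Theorem \ref{t.tempered}}\label{s.tempered}

Throughout this section $X=X_a$, the integer $n$ is large, and
$$
R=2e^{\sqrt n},\qquad\Lambda=e^R .
$$
Thus any quantity bounded by $R^Ce^{Cn^3}$ is at most $\Lambda$. The derivatives of $\vf^t$ of order at most $3$ are bounded by $Ce^{C|t|}$, and the derivative of $Q$ is bounded by $C/\nu$. So Proposition \ref{p.tame}(1) gives
\begin{equation}\label{e.lip}
|\vf^tx-\vf^{t'}x'|+\|\Psi^t(x)-\Psi^{t'}(x')\|\leq\Lambda\big(|x-x'|+|t-t'|\big)
\end{equation}
whenever $\nu(x)\geq1/(4R)$, $|x-x'|\leq1/\Lambda$, $|t|\leq n^3$ and $|t-t'|\leq1$.

\medskip\noindent
{\sc Returns:} A pair $(x,t)$ is a {\em $\delta$-return} if $t\geq\tau$ and $|\vf^tx-x|\leq\delta$. It is {\em $\rho$-simple} if $|\vf^ux-x|\geq\rho$ for all $u\in[\tau,t-\tau]$.

\medskip
By Proposition \ref{p.tame}(2), a $\delta$-return with $\nu(x)\geq1/(4R)$ and $\delta\leq1/\Lambda$ has $t>10\tau$.

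\subsection{Returns that are not simple}

These inherit their margin from a shorter return.

\begin{lemma}\label{l.nonsimple}
Let $\nu(x)\geq1/R$, $t\leq2n$ and $\delta\leq\rho\leq\Lambda^{-R}$. If $(x,t)$ is a $\delta$-return that is not $\rho$-simple, then there is $u\leq t/2$ such that $(x,u)$ is a $2\Lambda\rho$-return and
$$
\mu(\Psi^t(x))\geq\frac{c}{n}\Big(\mu(\Psi^u(x))-\Lambda^C\rho^{1/m}\Big).
$$
\end{lemma}

\begin{proof}
There is $u\in[\tau,t-\tau]$ with $|\vf^ux-x|<\rho$. By \eqref{e.lip}, $|\vf^{t-u}x-x|\leq\Lambda\rho+\delta$. Replacing $u$ by $t-u$ if necessary, we get $u\leq t/2$, and $(x,u)$ is a $2\Lambda\rho$-return.

By the pigeonhole principle there are integers $i$ and $1\leq j\leq Cn$ with $|iu-jt|\leq\tau$. We have $i\geq1$ because $t>10\tau$, and both $iu$ and $jt$ are at most $Cn^2$. By \eqref{e.lip}, the points $\vf^{lu}x$ for $l\leq i$, and $\vf^{lt}x$ for $l\leq j$, are within $\Lambda^C\rho$ of $x$. The cocycle identity and \eqref{e.lip} then give
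$$
\|\Psi^{iu}(x)-\Psi^u(x)^i\|+\|\Psi^{jt}(x)-\Psi^t(x)^j\|\leq\Lambda^C\rho .
$$
Proposition \ref{p.tame}(2), applied at $\vf^{iu}x$, shows that $|iu-jt|\leq\Lambda^C\rho$. Hence $\|\Psi^u(x)^i-\Psi^t(x)^j\|\leq\Lambda^C\rho$. By (M1) and (M2),
$$
j\mu(\Psi^t(x))\geq\mu(\Psi^t(x)^j)\geq\mu(\Psi^u(x))-\Lambda^C\rho^{1/m}.\qedhere
$$
\end{proof}

\subsection{Perturbation of simple returns}

Fix $(x,t)$ with $\nu(x)\geq1/(2R)$ and $\tau\leq t\leq3n$. Choose an orthonormal basis of $T_xM\cap X_0(x)^\perp$. Projecting it to $N_x$ and orthonormalizing gives an isometry $E:\R^{d-1}\to N_x$ that depends smoothly on $X(x)$. Define
$$
\Phi(a)=\big(\Pi(x)(\vf^tx-x),\ A\big)\in T_xM\times\R^{(d-1)\times(d-1)},
\qquad A=E^T\Psi^t(x)E .
$$
By (M1), $\mu(A)=\mu(\Psi^t(x))$.

The same formula defines $\Phi$ for any smooth field close to $X$. Let $\dot\Phi(W)$ be its derivative at $X$ in the direction of a vector field $W$. By the variational equations, $\dot\Phi(W)$ depends only on the $1$-jet of $W$ along $\vf^{[0,t]}x$, and
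\begin{equation}\label{e.var}
|\dot\Phi(W)|\leq\Lambda\|W\|_{C^1}.
\end{equation}
The fields $\epsilon f\Pi x^\alpha$ are bounded in $C^3$ uniformly in $\alpha$. Hence all partial derivatives of $\Phi$ of order $1$ and $2$ with respect to the coordinates of $a$ are bounded by $\Lambda$.

\begin{lemma}\label{l.control}
Let $\rho\leq\Lambda^{-R}$ and $L=R^5\log(1/\rho)$. Assume that $(x,t)$ is a $\rho$-simple $\rho$-return for $X=X_a$. Then for every unit vector $e$ in the target of $\Phi$ there is a polynomial map $P:\R^m\to\R^m$, of degree at most $L$ and with coefficients bounded by $e^L$, such that
$$
|\dot\Phi(\epsilon f\Pi P)-e|\leq1/2 .
$$
\end{lemma}

\begin{proof}
Let $p=\vf^{2\tau}x$. We use the maps $h$ and $y=(y_1,y')$ of Proposition \ref{p.tame} at $p$, and write $b=r_1\nu(p)\geq c/R$ for the radius of $B_p$. By Proposition \ref{p.tame}(2), neither $x$ nor $\vf^tx$ lies in the closure of $B_p$.

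\medskip\noindent
{\sc Step 1 (The required jet).}
Let $W$ be a smooth field supported in $B_p$, and put $Z=\int_0^t(\vf^s)^*W\,ds$. The first variation of the map $\vf^t$ in the direction $W$ is $D\vf^t\cdot Z$. Since $W$ vanishes near $x$ and near $\vf^tx$, the vector $\dot\Phi(W)$ is a linear function of the $1$-jet of $Z$ at $x$, with norm at most $\Lambda^C$.

Its first component is $\Pi(x)D\vf^t(x)Z(x)$. If $Z(x)=0$, its second component is $A\,E^TDZ(x)E$. Since $\vf^tx$ is $\rho$-close to $x$, both $\Pi(x)D\vf^t(x)$ and $A$ have inverses bounded by $\Lambda^C$.

Consider the jets at $x$ obtained by pulling back, under $\vf^{2\tau}$, the fields written in the chart $h$ as
\begin{equation}\label{e.jet}
\xi_0+B_0y',\qquad\xi_0\in\R^d,\quad B_0\in\R^{d\times(d-1)}.
\end{equation}
The value at $x$ of such a jet is arbitrary. When it is zero, the derivative is an arbitrary endomorphism of $T_xM$ that kills $X(x)$. So we can first choose $\xi_0$ to match the first component of $e$, and then $B_0$ to match the second. We obtain $|\xi_0|+\|B_0\|\leq\Lambda^C$ such that $\dot\Phi(W)=e$ whenever $(\vf^{2\tau})_*Z$ has the $1$-jet \eqref{e.jet} at $p$.

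\medskip\noindent
{\sc Step 2 (A smooth perturbation).}
By Proposition \ref{p.tame}(2), if $s\in[0,t]$ and $\vf^sx\in B_p$, then either $|s-2\tau|<r_0$ or $s>12\tau$. Let $y'_1,\dots,y'_J\in\R^{d-1}$ be the values of $y'(\vf^sx)$ at the times of the second kind. Each of them accounts for a time $2r_0$ spent in the chart, so $J\leq Cn$. Moreover $h(0,y'_k)=\vf^{2\tau}(\vf^ux)$ for some $u\in[\tau,t-\tau]$. Since the return is $\rho$-simple, $|y'_k|\geq c\rho$. Put
$$
q(y')=\prod_{k=1}^J\Big(1-\frac{\langle y',y'_k\rangle}{|y'_k|^2}\Big)^2 .
$$
Then $q(0)=1$ and $|\nabla q(0)|\leq Cn/\rho$. Also $|q|\leq\rho^{-Cn}$ on $\Delta$, and $q$ vanishes to second order at each $y'_k$.

Let $D=\lceil R\log(1/\rho)\rceil$ and $\lambda=\lceil R^3D\rceil$, so that $\lambda\leq1/\rho$. Consider the polynomial
$$
G(z)=\Big(1-\sum_i(z_i-p_i)^2\Big)^\lambda ,
$$
which takes values in $[0,1]$ on $M$. Let $\chi:\R^m\to[0,1]$ be smooth, equal to $1$ on $B(p,b/4)$, supported in $B(p,b/2)$, with $|\nabla\chi|\leq C/b$. For $\xi\in\R^d$ and $B\in\R^{d\times(d-1)}$ define
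$$
w=q(y')\,Dh(y)(\xi+By'),\qquad W=\chi\,G\,w .
$$
The map $w$ is holomorphic on $B_p$, and $W$ is a smooth vector field on $M$.

The $1$-jet of $W$ vanishes at $\vf^sx$ for all times $s$ of the second kind. Therefore $(\vf^{2\tau})_*Z$ has the same $1$-jet at $p$ as the field
$$
I(y')\,q(y')\,(\xi+By'),\qquad\text{where }I(y')=\int_{-r_0}^{r_0}(\chi G)(h(s,y'))\,ds .
$$
We have $I(0)\geq c/\lambda$ and $|\nabla I(0)|\leq C\lambda$. This jet equals \eqref{e.jet} if
$$
\xi=\xi_0/I(0),\qquad B=\big(B_0-\xi\otimes\nabla(Iq)(0)\big)/I(0).
$$
With this choice $\dot\Phi(W)=e$, and $|\xi|+\|B\|\leq\rho^{-5}$.

\medskip\noindent
{\sc Step 3 (Polynomial approximation).}
By Proposition \ref{p.tame}(4), the map $H=w/(\epsilon f)$ is holomorphic on $B_p$ and bounded by $\rho^{-Cn}$. Let $H_D$ be its Taylor polynomial of degree $D$ at $p$. The Cauchy estimates give:
\begin{enumerate}[$\circ$]
\item $\|H-H_D\|_{C^1}\leq\rho^{-Cn}2^{-D}\leq\rho^{R/2}$ on $B(p,b/2)$;
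\item $\|H_D\|_{C^1}\leq\rho^{-Cn}(CR)^D$ on the unit polydisc of $\C^m$.
\end{enumerate}
On $M\setminus B(p,b/4)$ we have
$$
G+|\nabla G|\leq C\lambda e^{-\lambda b^2/16}\leq C\lambda e^{-cRD},
$$
so both $GH_D$ and $\chi GH$ have $C^1$ norm at most $\rho^{R/2}$ there. Hence $P=GH_D$ satisfies $\|P-\chi GH\|_{C^1(M)}\leq\rho^{R/3}$.

Since $W=\epsilon f\Pi(\chi GH)$, estimate \eqref{e.var} gives $|\dot\Phi(\epsilon f\Pi P)-e|\leq C\Lambda\rho^{R/3}\leq1/2$. Finally, $P$ has degree at most $2\lambda+D\leq L$. It is bounded by $C^\lambda\rho^{-Cn}(CR)^D\leq e^L$ on the unit polydisc, and so are its coefficients.
\end{proof}

\subsection{Probability of a bad simple return}

The next lemma turns the control just obtained into a measure estimate.

\begin{lemma}\label{l.measure}
Let $\Phi:[-1,1]^D\to\R^k$ have partial derivatives of order $1$ and $2$ bounded by $S$, where $S\geq\max(D,2)$. Let $\mathcal G$ be the set of points $a$ such that $D\Phi(a)([-S,S]^D)$ contains the unit ball. Then, for every Borel set $\mathcal E\subset\R^k$, the normalized Lebesgue measure of $\mathcal G\cap\Phi^{-1}(\mathcal E)$ is at most $S^{K}\Leb(\mathcal E)$, where $K$ depends only on $k$.
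\end{lemma}

\begin{proof}
At a point of $\mathcal G$, the matrix $D\Phi$ has a right inverse with entries bounded by $S$. By the Cauchy--Binet formula, one of its $k\times k$ minors is at least $S^{-K_1}$ in absolute value. There are at most $S^k$ minors.

Fix one of them and freeze the other $D-k$ coordinates. Divide $[-1,1]^k$ into cubes of side about $S^{-K_2}$, with $K_2$ large. If a cube contains a point where the minor is at least $S^{-K_1}$, then $\Phi$ is injective on it with Jacobian at least $S^{-K_1}/2$. So the preimage of $\mathcal E$ in that cube has measure at most $2S^{K_1}\Leb(\mathcal E)$. Sum over the cubes and the minors, and apply Fubini's theorem.
\end{proof}

\begin{proposition}\label{p.bad}
Let $\gamma\leq\rho\leq\Lambda^{-R}$ and $\delta=\gamma^{2m}$. Outside a set of parameters of probability at most $\gamma\rho^{-CR^5}$, every $\rho$-simple $\delta$-return $(x,t)$ with $\nu(x)\geq1/R$ and $t\leq2n$ satisfies $\mu(\Psi^t(x))>\gamma$.
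\end{proposition}

\begin{proof}
Call $(x',t')$ {\em bad} for $a$ if it is a $\rho^2$-simple $\Lambda^2\delta$-return with $\nu(x')\geq1/(2R)$, $t'\leq3n$ and $\mu(\Psi^{t'}(x'))\leq2\gamma$. This is a Borel condition on $(a,x',t')$.

We first fix $(x',t')$, with its map $\Phi$, and estimate the probability that it is bad. Let $L=2R^5\log(1/\rho)$ and freeze all $a_\alpha$ with $|\alpha|>L$. If $(x',t')$ is bad for $a$, then Lemma \ref{l.control} applies with $\rho^2$ in place of $\rho$. It shows that the image under $D\Phi(a)$ of the cube of radius $e^L$ comes within $1/2$ of every unit vector. This image is compact and convex, so it contains the ball of radius $1/2$. Thus $a$ lies in the set $\mathcal G$ of Lemma \ref{l.measure}, with $S=2e^L$. Moreover $\Phi(a)$ belongs to
$$
\mathcal E=\{|z|\leq\Lambda^2\delta\}\times\{\|A\|\leq\Lambda,\ \mu(A)\leq2\gamma\},
$$
and $\Leb(\mathcal E)\leq\Lambda^C\delta^d\gamma$ by (M3). Therefore
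\begin{equation}\label{e.prob}
\PP\big((x',t')\text{ is bad}\big)\leq\rho^{-CR^5}\delta^d\gamma .
\end{equation}

Now suppose that $X_a$ has a return $(x,t)$ as in the statement, but with $\mu(\Psi^t(x))\leq\gamma$. We claim that $(x',t')$ is bad whenever $|t'-t|\leq\delta$ and $|x'-\vf^sx|\leq\delta$ for some $s\in[0,\tau]$.

Proposition \ref{p.tame}(2) gives $\nu(x')\geq1/(2R)$. The map $\vf^s$ is bi-Lipschitz with a uniform constant. Together with \eqref{e.lip}, this shows that $(x',t')$ is a $\Lambda^2\delta$-return, and that it is $\rho^2$-simple because $c\rho-3\Lambda\delta\geq\rho^2$. Finally,
$$
\Psi^t(\vf^sx)=\Psi^s(\vf^tx)\,\Psi^t(x)\,\Psi^{-s}(\vf^sx).
$$
So $\Psi^{t'}(x')$ is within $\Lambda^C\delta$ of $\Psi^s(x)\Psi^t(x)\Psi^{-s}(\vf^sx)$, which by (M1) has the same margin as $\Psi^t(x)$. By (M2), $\mu(\Psi^{t'}(x'))\leq\gamma+\Lambda^C\gamma^2\leq2\gamma$. This proves the claim.

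The arc $\vf^{[0,\tau]}x$ has diameter at least $c/R$. Hence the pairs in the claim fill a volume at least $\delta^d/\Lambda$ in $M\times[0,3n]$. On the other hand, by \eqref{e.prob} and Fubini's theorem, the expected volume of the set of bad pairs is at most $Cn\rho^{-CR^5}\delta^d\gamma$. Markov's inequality concludes the proof.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{t.tempered}]
Fix a large $n$, and put
$$
T_k=10\tau\,2^k,\qquad\gamma_k=\exp(-R^{6(k+1)}),\qquad
\delta_k=\gamma_k^{2m},\qquad\rho_k=\gamma_{k-1}^{4m}.
$$
Let $k_n$ be the least $k$ with $T_k\geq n$. Then $T_{k_n}\leq2n$ and $k_n\leq C\log n$. Consider the following statement.

\smallskip\noindent
$(H_k)$\quad Every $\delta_k$-return $(x,t)$ with $\nu(x)\geq1/R$ and $t\leq T_k$ has $\mu(\Psi^t(x))\geq\gamma_k$.

\smallskip
For $1\leq k\leq k_n$, discard the exceptional set of Proposition \ref{p.bad} with $\gamma=\gamma_k$ and $\rho=\rho_k$. Its probability is at most
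$$
\exp\big(CR^{6k+5}-R^{6k+6}\big)\leq e^{-R}.
$$
We show that $(H_k)$ holds for all $k\leq k_n$ and all remaining parameters.

The statement $(H_0)$ is empty, since returns have $t>10\tau$. Assume $(H_{k-1})$, and let $(x,t)$ be as in $(H_k)$. If it is $\rho_k$-simple, Proposition \ref{p.bad} gives the conclusion. Otherwise let $u\leq T_{k-1}$ be given by Lemma \ref{l.nonsimple}. Since $2\Lambda\rho_k\leq\delta_{k-1}$, the hypothesis $(H_{k-1})$ applies to $(x,u)$. Hence
$$
\mu(\Psi^t(x))\geq\frac cn\big(\gamma_{k-1}-\Lambda^C\gamma_{k-1}^4\big)\geq\gamma_k .
$$

Thus $(H_{k_n})$ fails with probability at most $k_ne^{-R}$, which is summable in $n$. By the Borel--Cantelli lemma, for almost every $a$ it holds for all large $n$. An orbit in $\mathcal P_n(X_a)$ contains a point $x$ with $\nu(x)\geq1/R$. Its least period $t$ exceeds $10\tau$ by Proposition \ref{p.tame}(2), so $(x,t)$ is a $0$-return. Its margin is therefore at least $\gamma_{k_n}$. Finally,
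$$
\log\log(1/\gamma_{k_n})=6(k_n+1)\log R\leq C\sqrt n\log n\leq n^{2/3}.\qedhere
$$
\end{proof}

\section{Counting orbits: proof of Theorem \ref{t.count}}\label{s.count}

Let $X$ be analytic and tempered, and write $\psi=\vf^1$. In this section constants depend on $X$, and we apply Proposition \ref{p.tame} with $X_0=X$.

Choose $\beta>0$ and $K\geq2$ such that $(s,z)\mapsto\vf^s(z)$ is holomorphic, bounded and $K$-Lipschitz in $z$, for $s\in\C$ within $3\beta$ of $[0,1]$ and $z\in\C^m$ within $3\beta$ of $M$. Decreasing $\beta$, we may assume that each point of $M$ is the center of a local parametrization $\sigma$ of $M$ that is holomorphic on $\{|\zeta|<2\beta\}\subset\C^d$ and uniformly bi-Lipschitz.

Fix $\ve>0$ much smaller than $\beta$. Let $\mathcal S_n\subset M$ be a set of least cardinality such that every $x\in M$ has some $x_0\in\mathcal S_n$ with $|\psi^lx-\psi^lx_0|<\ve/2$ for $0\leq l\leq n$. By Bowen's definition of entropy,
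\begin{equation}\label{e.bowen}
\limsup_{n\to\infty}\frac1n\log\#\mathcal S_n\leq\htop(X).
\end{equation}

\subsection{Periodic orbits as zeros of a holomorphic map}

Take an orbit in $\mathcal P_n(X)$. At one of its points, some component $X_i$ of $X$ has absolute value at least $|X|/\sqrt m\geq e^{-\sqrt n}/\sqrt m$. By Proposition \ref{p.tame}(2), $|X_i|\geq ce^{-\sqrt n}$ during a time $\tau$. So the orbit contains a point $x$ where $|X_i(x)|\geq ce^{-\sqrt n}$ and whose $i$-th coordinate $\omega$ lies in a fixed grid of at most $Ce^{\sqrt n}$ values.

Write the least period as $t=j+s$, with $j\leq n$ an integer and $s\in[0,1)$. Choose $s_0\in\beta\mathbb Z\cap[0,1]$ with $|s-s_0|<\beta$, and choose $x_0\in\mathcal S_n$ associated to $x$. We call $(i,\omega,j,s_0,x_0)$ the {\em type} of the orbit. There are at most $Cne^{\sqrt n}\#\mathcal S_n$ types.

Fix a type, put $x_l=\psi^lx_0$, and let $\sigma$ be centered at $x_0$. Let
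$$
U=\{w=(\zeta,s)\in\C^{d+1}:|\zeta|<2\beta,\ |s-s_0|<2\beta\}.
$$
For $w\in U$ and $|z-x_j|<2\beta$, define
$$
\widetilde F(z,w)=\big(\vf^s(z)-\sigma(\zeta),\ \sigma_i(\zeta)-\omega\big)\in\C^{m+1}.
$$
On the open set
$$
\Omega=\{w\in U:|\psi^l\sigma(\zeta)-x_l|<\ve\text{ for }0\leq l\leq j\}
$$
we define $F(w)=\widetilde F(\psi^j\sigma(\zeta),w)$. This map is holomorphic and bounded. Each orbit of the given type yields a real zero $w_*$ of $F$, with $|\zeta_*|<\beta$ and $|s_*-s_0|<\beta$. Distinct orbits yield distinct zeros.

\begin{lemma}\label{l.nondeg}
Let $N=(d+1)\exp(n^{2/3})$. If $n$ is large, the closed ball $B_*$ of center $w_*$ and radius $e^{-2N}$ is contained in $\Omega$, and
$$
|F(w)-F(w')|\geq\tfrac12e^{-N}|w-w'|\qquad\text{for all }w,w'\in B_* .
$$
\end{lemma}

\begin{proof}
Identify a real tangent vector at $w_*$ with a pair $(v,\dot s)\in T_xM\times\R$. Its image under $DF(w_*)$ is
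$$
\big((D\vf^t(x)-I)v+\dot sX(x),\ v_i\big).
$$
The projection of the first component to $N_x$ is $(\Psi^t(x)-I)Q(x)v$. If $\gamma$ is the margin of the orbit, every eigenvalue of $\Psi^t(x)$ on $N_x$ is at distance at least $\gamma/2$ from $1$. So the inverse of $\Psi^t(x)-I$ on $N_x$ is bounded by $e^{Cn}\gamma^{-d}$, and this controls $Q(x)v$.

Since $|X_i(x)|\geq ce^{-\sqrt n}$, the entry $v_i$ then controls the component of $v$ along $X(x)$, and the first component controls $\dot s$. As $X$ is tempered, the least singular value of $DF(w_*)$ is at least $e^{-Cn}\gamma^d\geq e^{-N}$. This matrix is real, so the bound also holds for complex vectors.

The set $\Omega$ contains the ball of center $w_*$ and radius $c\ve K^{-n}$. By the Cauchy estimates, $\|D^2F\|\leq C\ve^{-2}K^{2n}$ on the ball of half that radius. This is much smaller than $e^N$ when $n$ is large, and the lemma follows.
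\end{proof}

\subsection{A plurisubharmonic function for each type}

Put $\kappa=e^{-4N}$ and
$$
\theta=\frac{\log(K\beta/\ve)}{\log(\beta/\ve)} .
$$
The number $\theta$ does not depend on $n$, and $\theta\to1$ as $\ve\to0$.

\begin{lemma}\label{l.psh}
There is a continuous psh function $v$ on $U$ such that $0\leq v\leq C_\ve\theta^nN$ on $U$ and $v=\log(1+|F|^2/\kappa^2)$ on $\Omega$.
\end{lemma}

\begin{proof}
The function $u=\log(1+|\widetilde F|^2/\kappa^2)$ is psh and non-negative. Choose $A_j=CN$ so that $u\leq A_j\log(\beta/\ve)$, and put $A_l=\theta^{j-l}A_j$. Consider the psh functions
$$
g_l(z)=A_l\log(|z-x_l|/\ve).
$$
We define $v_l$ on $\C^m\times U$ by descending induction on $l$. Put $u_j=u$, and $u_l(z,w)=v_{l+1}(\psi(z),w)$ for $l<j$. Then let
$$
v_l(z,w)=\begin{cases}
\max\big(u_l(z,w),g_l(z)\big)&\text{if }|z-x_l|\leq\beta,\\
g_l(z)&\text{if }|z-x_l|>\beta.
\end{cases}
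$$
We claim that $u_l\leq A_l\log(\beta/\ve)$ when $|z-x_l|\leq\beta$. Granting this for some $l$, the two definitions agree on $|z-x_l|=\beta$. So $v_l$ is continuous, non-negative and psh, and
\begin{equation}\label{e.growth}
v_l(z,w)\leq A_l\log\big(\max(|z-x_l|,\beta)/\ve\big).
\end{equation}
The claim holds for $l=j$. Suppose that it holds for $l+1$, and let $|z-x_l|\leq\beta$. Then $|\psi(z)-x_{l+1}|\leq K\beta$, and \eqref{e.growth} gives
$$
u_l(z,w)\leq A_{l+1}\log(K\beta/\ve)=A_l\log(\beta/\ve).
$$
This proves the claim.

Put $v(w)=v_0(\sigma(\zeta),w)$. The upper bound follows from \eqref{e.growth}. If $w\in\Omega$, each $g_l$ is negative at $\psi^l\sigma(\zeta)$, whereas $u_l\geq0$. Hence $v(w)=u(\psi^j\sigma(\zeta),w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.count}]
Fix a type. For each zero $w_*$ coming from an orbit of this type, let $V_*=\{w\in B_*:|F(w)|<\kappa\}$. By Lemma \ref{l.nondeg}, $V_*$ lies within $2e^{-3N}$ of $w_*$, and $B_*$ contains no other zero of $F$. So the sets $V_*$ are pairwise disjoint. They lie in a fixed compact subset of $U$.

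The same lemma shows that $F/\kappa$ embeds $V_*$ as a closed complex submanifold of the unit ball of $\C^{m+1}$, of dimension $d+1$, passing through $0$. On that ball $dd^c\log(1+|z|^2)\geq\frac14dd^c|z|^2$. By Lemma \ref{l.psh} and Lelong's inequality,
$$
\int_{V_*}(dd^cv)^{d+1}\geq c .
$$
By the Chern--Levine--Nirenberg inequality, there are at most $C_\ve(\theta^nN)^{d+1}$ orbits of the given type. Summing over the types,
$$
\#\mathcal P_n(X)\leq C_\ve\,ne^{\sqrt n}\,(\theta^nN)^{d+1}\,\#\mathcal S_n .
$$
Since $\log N=o(n)$, estimate \eqref{e.bowen} gives
$$
\limsup_{n\to\infty}\frac1n\log\#\mathcal P_n(X)\leq\htop(X)+(d+1)\log\theta .
$$
Letting $\ve\to0$ concludes the proof.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{A detailed statement}

\begin{theorem}\label{t.detailed}
Let $X_0$ be any analytic vector field on $M$, and let $\epsilon>0$ be small. For $\PP$-almost every $a$, the analytic vector field $X=X_a$ has the following properties.
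\begin{enumerate}[{\rm (1)}]
\item It has the same zeros as $X_0$, with the same linear parts.
\item All its periodic orbits are hyperbolic.
\item $\limsup_{n}\frac1n\log\#\mathcal P_n(X)\leq\htop(X)$.
\item If no linear part at a zero has an eigenvalue in $i\R\setminus\{0\}$, then $X$ is an Artin--Mazur vector field.
\end{enumerate}
\end{theorem}

For part (4) we need to know that short periodic orbits cannot be very slow. The argument is a variant of Yorke's lower bound on periods \cite{Yor}.

\begin{lemma}\label{l.slow}
Let $X$ be analytic, and assume that no linear part at a zero has an eigenvalue in $i\R\setminus\{0\}$. Then, for all large $n$, every periodic orbit of least period at most $n$ belongs to $\mathcal P_n(X)$.
\end{lemma}

\begin{proof}
Let $A(x)$ be the $m\times m$ derivative of $X\circ\pi$ at $x\in M$. At a zero, its eigenvalues are those of the linear part, together with $0$.

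Suppose that $x$ has period $t\leq n$, and that $|X|<e^{-\sqrt n}$ along its orbit. The function $Y(s)=X(\vf^sx)$ is $t$-periodic, non-zero and of mean zero. It satisfies $Y'=A(\vf^sx)Y$, and $\|A(\vf^sx)-A(x)\|\leq\eta$, where $\eta=Cne^{-\sqrt n}$.

By Parseval's identity, some non-zero Fourier coefficient $\widehat Y$ of $Y$, of frequency $\omega\in\frac{2\pi}t\mathbb Z\setminus\{0\}$, satisfies $|(i\omega-A(x))\widehat Y|\leq\eta|\widehat Y|$. Hence $2\pi/n\leq|\omega|\leq C$ and $|\det(i\omega-A(x))|\leq C\eta$.

The analytic function
$$
(x,\omega)\longmapsto|X(x)|^2+|\det(i\omega-A(x))|^2
$$
on $M\times[-C,C]$ can vanish only where $\omega=0$. By the \L ojasiewicz inequality it is at least $c|\omega|^K$ for some $K$. So $cn^{-K}\leq Cn^2e^{-2\sqrt n}$, which is false for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.detailed}]
Part (1) holds because $|X_a-X_0|\leq|X_0|/10$ and $f$ vanishes to second order at the zeros of $X_0$. By Theorem \ref{t.tempered}, $X$ is almost surely tempered. Each periodic orbit belongs to $\mathcal P_n(X)$ for all large $n$, so it has positive margin. This is (2). Part (3) is Theorem \ref{t.count}. Part (4) follows from (2), (3) and Lemma \ref{l.slow}.
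\end{proof}

\subsection{Density}

\begin{proof}[Proof of the Main Theorem]
The first assertion follows from Theorem \ref{t.detailed}, since $X_a\to X_0$ in the $C^\infty$ topology as $\epsilon\to0$, uniformly in $a$.

For the second, the vector fields whose zeros are all hyperbolic form an open and dense subset of the $C^r$ vector fields. By the Weierstrass theorem, the analytic fields $\Pi P$, with $P$ polynomial, are also dense. So every non-empty $C^r$ open set contains an analytic field $X_0$ with only hyperbolic zeros, and the first assertion applies to it.
\end{proof}

\end{document}
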